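\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{oquestion}{Open Question}
\newcommand{\LIS}{\mathrm{LIS}}
\newcommand{\eps}{\epsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\polylog}{polylog}

\title{Estimating the Longest Increasing Subsequence in One Pass:\\
A Polylogarithmic Approximation in $n^{\gamma}$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The length of the Longest Increasing Subsequence (LIS) of a stream of $n$ numbers can be approximated in one pass with about $\sqrt n$ space, and deterministic algorithms can do essentially no better. The power of randomization for this problem has been an open question since 2007.

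We show that for every constant $\gamma>0$, a randomized one-pass algorithm approximates the LIS of polynomially bounded integers within a factor $(\log n)^{O_\gamma(1)}$, using $O(n^\gamma)$ bits of space. No assumption is made on the length of the LIS. A deterministic algorithm with this approximation factor needs $\sqrt n/\polylog n$ bits.

The algorithm has two components. \emph{Column sampling} estimates the best chain through a sequence of blocks from a few of the blocks. It is based on maximum-entropy flows, and its total loss over nearly logarithmically many scales is only polylogarithmic. \emph{Grid refinement} finds, before a block arrives, a short list of values from which a long chain can enter the block.
\end{abstract}

\section{Introduction}

The Longest Increasing Subsequence (LIS) is one of the basic measures of how sorted a sequence is. Patience Sorting \cite{AD99} computes its length while reading the sequence from left to right. It keeps, for each $k$, the smallest value that ends an increasing subsequence of length $k$, and so it may store as many as $n$ values.

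Approximation saves space. Gopalan, Jayram, Krauthgamer and Kumar \cite{GJKK07} gave a deterministic one-pass $(1+\eps)$-approximation that uses $\tilde O(\sqrt n)$ space. G\'al and Gopalan \cite{GG07} and Erg\"un and Jowhari \cite{EJ08} showed that deterministic algorithms need $\Omega(\sqrt n)$ space. Chakrabarti \cite{Cha12} then showed that the communication problems behind these bounds are easy for randomized protocols, but this did not lead to a better algorithm. The randomized complexity is a well-known open problem \cite{P44}. G\'al, Kol, Saxena and Yu \cite{GKSY26} report that the best lower bound is $\Omega(\log n)$ and that the best upper bound is the deterministic one.

Much more is known about sublinear \emph{time}. Following \cite{SS17,RSSS19}, Andoni, Shekel Nosatzki, Sinha and Stein \cite{ANSS22} gave a non-adaptive algorithm with approximation $1/\lambda^{o(1)}$ and running time $n^{o(1)}/\lambda$ when $\LIS\ge\lambda n$. They note that it yields an $n^{o(1)}$-approximation for streams, but in $O(n^{1/2+\eps})$ space. The square root appears for a simple reason. When $\LIS\approx\sqrt n$, Patience Sorting stores $\sqrt n$ values, and a random sample needs $\sqrt n$ elements to meet the optimal subsequence even once. This leads to the following question:

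\begin{center}\emph{Can one pass estimate the LIS with far less memory than either Patience Sorting or sampling?}\end{center}

\subsection{Our contributions}

We show that an arbitrarily small power of the input length suffices for a polylogarithmic approximation.

\begin{theorem}[Main theorem]\label{thm:main}
For every $\gamma>0$ there are a constant $C$ and a randomized one-pass algorithm with the following guarantee. Given $N$ and a stream $y$ of at most $N$ integers from $\{0,\dots,N-1\}$, it uses $O(N^\gamma)$ bits of space, and with probability $1-N^{-\omega(1)}$ its output satisfies
\[
\LIS(y)/(\log N)^{C}\ \le\ \widehat{\LIS}\ \le\ \LIS(y).
\]
\end{theorem}

The space bound includes all random bits and all workspace. We know of no published one-pass algorithm with $N^{1/2-\Omega(1)}$ space and a subpolynomial approximation factor. Randomization is necessary: the argument of \cite{GG07,EJ08} shows that a deterministic algorithm with the same factor needs $\sqrt N/\polylog N$ bits (Appendix~\ref{app:det}).

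The theorem also applies to the Longest Common Subsequence (LCS) in the asymmetric streaming model, where one string is streamed and the other is available by random access. There, a $(1+\eps)$-approximation is known in $\tilde O(\sqrt n)$ space \cite{CFH21}.

\begin{corollary}
For every $\gamma>0$, the LCS of two strings of length $n$ can be approximated within $(\log n)^{O_\gamma(1)}$ in the one-pass asymmetric model, using $O(n^\gamma)$ bits.
\end{corollary}
\begin{proof}
As in \cite{HS77}, replace each streamed symbol by the decreasing list of its positions in the other string. The LIS of the result is the LCS. Apply Theorem~\ref{thm:main} with $N=n^2+1$ and exponent $\gamma/2$.
\end{proof}

\paragraph{Technical Contributions.} The proof has two parts, which are outlined in Section~\ref{sec:overview}.
\begin{itemize}
\item We give a non-adaptive estimator for the heaviest chain of at most $\ell$ intervals through $q$ columns. It reads each column with probability $q^{\delta}/\ell$, for any constant $\delta>0$, and its multiplicative error is polylogarithmic.
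\item A streaming algorithm cannot afford to read even one column in full. We show how to select, from the past alone, the few entries of a column that matter. The selection refines a grid on the values in a constant number of stages.
\end{itemize}

Our result does not settle the problem of \cite{P44}. The approximation factor is not constant, its exponent $C$ grows quickly with $1/\gamma$, and the time per stream element is quasi-polynomial. In particular, we leave the following open.

\begin{oquestion}[$(1+\eps)$-approximation]
Can a randomized one-pass algorithm approximate the LIS within $1+\eps$ in $N^{o(1)}$ space?
\end{oquestion}

Section~\ref{sec:prelim} sets up notation. Section~\ref{sec:main} states the guarantees of the subroutines and derives Theorem~\ref{thm:main} from them. These guarantees are proved in Sections~\ref{sec:scan}, \ref{sec:sample} and~\ref{sec:block}.

\subsection{Related work}

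The complementary quantity $n-\LIS$ is much easier to stream. Saks and Seshadhri \cite{SS13} approximate it within $1+\eps$ in $O(\eps^{-1}\log^2 n)$ space, which gives a multiplicative estimate of the LIS in space $\tilde O(n/\LIS)$. Lower bounds for LIS against white-box adversaries are proved in \cite{GKSY26}. Matsumoto and Kiyomi \cite{MK26} compute the LIS in polynomial time with $o(\sqrt n)$ bits of workspace, in a model where the input may be read repeatedly.

Several of our tools come from earlier work. Sampling along a tree of intervals is central to \cite{AKO10,ANSS22}, and our column problem is a weighted form of the Block-LIS problem of \cite{ANSS22}. Mao and Rubinstein \cite{MR26} sample the columns of an alignment grid at many scales. OpenAI's approximation scheme for edit distance \cite{OAI26} combines such sampling with online learning. We use its pattern of recursion, in which a node consults all of its children at earlier rounds and only sampled children at the current round. Both of these papers use the fact that an optimal alignment is nearly straight at most scales, which can fail for a short increasing subsequence. Our learner instead combines the logarithmic payoff of Cover's universal portfolios \cite{Cov91} with an entropy on marginals, as in Component Hedge \cite{KWK10}. We compute it by an iteration of Blahut--Arimoto type \cite{Ari72,Bla72}.

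\section{Preliminaries}\label{sec:prelim}

\paragraph{Parameters.} Fix an integer $K\ge 13/\gamma$ and let
\[
\eta=1/K,\qquad S=K^2,\qquad D=K^3,\qquad H=K^4 .
\]
Let $q$ be the least power of two with $q^H\ge N$, and put
\[
U=q^H=O(N),\qquad r=U^{1/S}=q^{K^2},\qquad \beta=q^{-\eta}.
\]
We assume that $N$ is large in terms of $K$, and otherwise use Patience Sorting. We pad the stream to length $U$ with blanks, which belong to no subsequence. A \emph{position} is an integer in $\{0,\dots,U\}$, thought of as a point on the value axis.

\paragraph{Conventions.} We write $A\lesssim B$ if $A\le(\log N)^{c}B$ for a constant $c$ that depends only on $K$. Every induction that uses $\lesssim$ has a number of steps that depends only on $K$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability $2^{-\Omega(\log^2N)}$. This allows union bounds over polynomially many events.

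\paragraph{The tree and its shapes.} Put a complete $q$-ary tree on the stream, with the leaves at level $0$ and the root at level $H$. The children of a node $X$ are $X_1,\dots,X_q$, in stream order. A \emph{shape} is a vector $(\ell_1,\dots,\ell_H)$ of powers of two in $[1,q]$. Given a shape, let $\mu_j=\ell_1\cdots\ell_j$, with $\mu_0=1$.

For positions $a\le e$ we define $M(X,a,e)$ as follows. At a leaf it is $1$ if the element lies in $[a,e)$, and $0$ otherwise. At level $j\ge1$,
\begin{equation}\label{eq:rec}
M(X,a,e)=\max\ \sum_{u=1}^{k}M(X_{i_u},c_{u-1},c_u),
\end{equation}
where the maximum is over $k\le\ell_j$, children $i_1<\dots<i_k$, and \emph{cuts} $a\le c_0\le\dots\le c_k\le e$. Thus $M(X,a,e)$ is the length of a longest increasing subsequence of $X$ with values in $[a,e)$ that meets at most $\ell_i$ children of each level-$i$ node. It is at most $\mu_j$, and it is monotone under inclusion of $[a,e)$.

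\begin{fact}\label{fact:shape}
For some shape, $M(\mathrm{root},0,U)\gtrsim\LIS(y)$ and, unless $y$ is empty, $M(\mathrm{root},0,U)=\mu_H$.
\end{fact}
\begin{proof}
We prune a longest increasing subsequence from the bottom up. Suppose that every level-$(j-1)$ node contains either $0$ or $\mu_{j-1}$ of its remaining elements. Group the nonempty level-$j$ nodes by their number of nonempty children, rounded down to a power of two. Keep the group with the most elements, let $\ell_j$ be its power of two, and keep exactly $\ell_j$ nonempty children of each of its nodes. Each level loses a factor of at most $2(\log q+1)$.
\end{proof}

\paragraph{Approximations.} Like \cite{ANSS22}, we allow both a multiplicative and an additive error.

\begin{definition}\label{def:est}
Let $X$ have level $j$. An \emph{estimate} of $M(X,a,\cdot)$ is a nondecreasing function $V(X,a,\cdot)$ with values in $\{0,1,2,4,8,\dots\}$ such that, for all $e\ge a$,
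\begin{equation}\label{eq:est}
V(X,a,e)\ \le\ M(X,a,e)\ \lesssim\ V(X,a,e)+\beta\mu_j .
\end{equation}
A \emph{level-$j$ estimator} is a streaming algorithm that receives a \emph{start} $a$, then reads a level-$j$ node $X$, and w.h.p.\ outputs an estimate of $M(X,a,\cdot)$.
\end{definition}

An estimate takes $O(\log^2N)$ bits. Any real function $V'$ that satisfies \eqref{eq:est} can be \emph{rounded} to an estimate: take $\max_{e'\le e}\lceil V'(e')\rceil$ and round it down to zero or a power of two. We use the same terms for other monotone integer functions in place of $M$.

\section{Technical overview}\label{sec:overview}

Suppose that a node is divided into \emph{columns}, that we have an estimator for a single column, and that an optimal subsequence uses $\Lambda$ of the columns. Patience Sorting over the columns runs about $\Lambda$ copies of the estimator at once, one from each pile top. Repeating this down the tree gives space about $\LIS(y)$.

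We will still run about $\Lambda$ copies on a column, but only on about a $1/\Lambda$ fraction of the columns. Different copies sample independently, so few of them are busy at the same time. The factor $\Lambda$ is then paid once, and does not multiply down the tree. There are two obstacles to this plan.

\paragraph{Estimating from few columns.} The best chain through a sample of the columns overfits the sample. We instead choose a \emph{distribution} over chains without looking at the sample, and use the sample only to evaluate it. The distribution is built recursively with polylogarithmic branching $b$, and is improved over $T\approx\eta\log_b q$ rounds. Each round multiplies the sampling rate by $b$.

The loss is controlled by an entropy. At each scale, the learner pays the logarithm of the ratio between the area of a rectangle and the area of the set of good places to cut it. These payments telescope to $O(\log N)$, in total over all scales \emph{and} all rounds. So the best round loses only a factor $e^{O(\log N/T)}=b^{O(1)}$.

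\paragraph{Finding the starts.} The starts for a column must be chosen before it arrives. The right starts are the pile tops, but these depend on the columns that we skipped.

We proceed in $S$ stages, where stage $s$ allows cuts only on a grid of spacing $U/r^s$. Given stage $s-1$, we compute approximate pile tops for its coarser grid, and use as starts the $r$ fine grid points just below each top. Consider a piece of the optimal subsequence. If there is a top just above its beginning, then its start is on our list. Otherwise the piece is seen from a lower top, and it moves a new pile top down past itself. If this happens often, then the coarse problem already has a long solution. Each stage multiplies the sampling rate by $q$, which is affordable because we treat $D\gg S$ levels of the tree together.

\section{Main Algorithm for Estimating LIS}\label{sec:main}

We first state the guarantees of the subroutines. Fix a shape. A level with small $\ell_j$ needs no sampling.

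\begin{lemma}[Single step; Section~\ref{sec:scan}]\label{lem:single}
A level-$(j-1)$ estimator yields a level-$j$ estimator that runs $\lesssim\ell_j$ copies of it at a time and uses $\lesssim q$ further bits.
\end{lemma}

The next theorem is an offline statement. An instance has $q$ columns, and column $i$ gives a weight $w_i(a,e)\in[0,1]$ to each pair of positions $a\le e$. A \emph{chain} in $[a,e]$ is a sequence of \emph{terms} $(i_u,a_u,e_u)$ with $i_1<\dots<i_k$ and $a\le a_1\le e_1\le a_2\le\dots\le e_k\le e$. Its weight is $\sum_u w_{i_u}(a_u,e_u)$.

\begin{theorem}[Column sampling; Section~\ref{sec:sample}]\label{thm:sample}
Let $1\le\ell\le q$, and let $W(a,e)$ be the largest weight of a chain in $[a,e]$ with at most $\ell$ terms. There is a random seed of $\lesssim q$ bits that determines a set $\Sigma\subseteq[q]$ with $\Pr[i\in\Sigma]\le q^{4\eta}/\ell$ for each $i$. There is also a function $\widehat W$ of the seed and the columns in $\Sigma$ such that, for every fixed instance, w.h.p.
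\[
\widehat W(a,e)\ \le\ W(a,e)\ \lesssim\ \widehat W(a,e)+\beta\ell\qquad\text{for all }a\le e.
\]
Given access to the seed and these columns, $\widehat W(a,e)\ge0$ is computable in workspace $\polylog N$.
\end{theorem}

We use it to climb many levels at once.

\begin{theorem}[Block step; Section~\ref{sec:block}]\label{thm:block}
Let $h<h'\le\min(H,h+D)$, suppose that $\ell_{h+1}\ge1/\beta$, and put $\Lambda=\mu_{h'}/\mu_h$. A level-$h$ estimator yields a level-$h'$ estimator with the following properties.
\begin{enumerate}
\item It begins by drawing a seed, which alone determines a set of \emph{active} level-$h$ nodes. Each node is active with probability $\lesssim q^{5K^2}/\Lambda$.
\item It runs $\lesssim r\Lambda$ copies of the level-$h$ estimator on each active node, and none on the other nodes.
\item It uses $\lesssim rq^{2D}$ further bits.
\end{enumerate}
\end{theorem}

\paragraph{Algorithm \textsc{StreamLIS}.} Do the following for all shapes in parallel, and return the largest result.
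\begin{enumerate}
\item Set $h=0$ and take the exact level-$0$ estimator.
\item While $h<H$: if $\ell_{h+1}<1/\beta$, apply a single step and increase $h$ by one. Otherwise apply a block step with $h'=\min(H,h+D)$, and set $h=h'$.
\item Run the level-$H$ estimator from the start $0$. The result is $V(\mathrm{root},0,U)$.
\end{enumerate}
Every copy of every estimator uses fresh randomness.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are $(\log q+1)^H\lesssim1$ shapes. W.h.p.\ each result is at most $M(\mathrm{root},0,U)\le\LIS(y)$. For nonempty $y$, the result $V$ for the shape of Fact~\ref{fact:shape} satisfies $\mu_H\lesssim V+\beta\mu_H$. Since $\beta$ is polynomially small, this gives $\LIS(y)\lesssim\mu_H\lesssim V$.

For the space bound, fix a shape and a stream element. Suppose that $m$ copies of one of the estimators are reading this element, and that together they run $m'$ copies of the next lower estimator. For a single step, $m'\lesssim q^\eta m$.

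For a block step, the $m$ copies all began at the start of the same node, and drew independent seeds at that moment. Condition on everything that happened before these draws, and let $p$ be the bound on the probability of being active. By the Chernoff bound, w.h.p.\ the current level-$h$ node is active for at most $2pm+O(\log^2N)$ of the copies. Since $\Lambda\le q^D$,
\[
m'\ \lesssim\ (pm+1)\,r\Lambda\ \lesssim\ q^{6K^2}m+rq^D .
\]
There are at most $H/D=K$ block steps and at most $H$ single steps. So w.h.p., at all times, the number of running copies is
\[
\lesssim\ rq^D\cdot q^{6K^3}\cdot q^{\eta H}\ \le\ q^{9K^3}.
\]
Each copy uses $\lesssim q^{3K^3}$ bits of its own. The total is $\lesssim q^{12K^3}=U^{12/K}$, which is $O(N^\gamma)$ including the hidden factors. The algorithm aborts if it would exceed this bound.
\end{proof}

\section{Scanning the Children of a Node}\label{sec:scan}

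This section gives a weighted form of Patience Sorting. Let $Z$ have level $j\ge 1$ and let $\cG$ be a set of positions. Suppose that each child has an integer function $0\le M'(Z_i,a,e)\le\mu_{j-1}$, defined for $a\le e$ in $\cG$ and monotone under inclusion. Suppose also that we can obtain estimates $V(Z_i,a,\cdot)$ of these functions. Define $M'(Z,\cdot,\cdot)$ by \eqref{eq:rec}, with the cuts restricted to $\cG$.

\paragraph{Algorithm \textsc{Scan}$(Z,t)$, for $t\in\cG$.} For each threshold $\theta\in\{1,2,4,\dots,2U\}$, keep \emph{tops} $p^\theta_0,\dots,p^\theta_{\ell_j}$. Initially $p_0^\theta=t$ and the others are $\infty$. For each child $Z_i$ in turn, obtain an estimate from every finite top. Then update all $k\ge1$ simultaneously by
\[
p_k^\theta\ \gets\ \min\bigl(p^\theta_k,\ \min\{e: V(Z_i,p^\theta_{k-1},e)\ge\theta\}\bigr).
\]
Write $f^\theta(e)=\max\{k:p^\theta_k\le e\}$. At the end, output $F(e)=\max_\theta\theta f^\theta(e)$.

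The \emph{anchors} of $Z_i$ are the finite tops just before $Z_i$ is read. There are $\lesssim\ell_j$ of them.

\begin{lemma}\label{lem:scan}
We have $F(e)\le M'(Z,t,e)$ for all $e\ge t$ in $\cG$. Moreover, let $k\le\ell_j$, let $i_1<\dots<i_k$, and let $t\le c_0\le\dots\le c_k$ lie in $\cG$. Then each $Z_{i_u}$ has an anchor $t_u\le c_{u-1}$ such that
\[
\sum_{u=1}^kM'(Z_{i_u},t_u,c_u)\ \lesssim\ F(c_k)+\beta\mu_j .
\]
In particular, $M'(Z,t,e)\lesssim F(e)+\beta\mu_j$.
\end{lemma}
\begin{proof}
A top $p_k^\theta\le e$ is witnessed by $k$ children that each contribute at least $\theta$ to \eqref{eq:rec}. This proves the first claim.

Let $t_u^\theta\le c_{u-1}$ be the top with index $f^\theta(c_{u-1})$ just before $Z_{i_u}$ is read. Say that $u$ \emph{succeeds} at $\theta$ if $V(Z_{i_u},t^\theta_u,c_u)\ge\theta$. In that case the new value of $f^\theta(c_u)$ either exceeds the old value of $f^\theta(c_{u-1})$ or equals $\ell_j$. Now $f^\theta$ is nondecreasing both in time and in its argument, and $k\le\ell_j$. Hence the number of successes at $\theta$ is at most the final value of $f^\theta(c_k)$.

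Let $\theta_u$ be the least threshold at which $u$ fails, and put $t_u=t_u^{\theta_u}$. If $\theta_u=1$, then $V(Z_{i_u},t_u,c_u)=0$. Otherwise this value is at most $\theta_u/2$, and $u$ succeeds at $\theta_u/2$. Therefore
\[
\sum_uV(Z_{i_u},t_u,c_u)\ \le\ \sum_\theta\theta f^\theta(c_k)\ \lesssim\ F(c_k).
\]
The second claim follows from \eqref{eq:est} and $k\mu_{j-1}\le\mu_j$. The third follows from the second by monotonicity.
\end{proof}

Lemma~\ref{lem:single} follows by taking $M'=M$, letting $\cG$ consist of all positions, and rounding $F$.

\section{Algorithm for Column Sampling: Proof of Theorem~\ref{thm:sample}}\label{sec:sample}

If $\ell\le q^{4\eta}$, we take $\Sigma=[q]$ and compute $W$ by divide and conquer on the number of terms. So assume that $\ell>q^{4\eta}$. Let $L$ be the least power of two with $L\ge\log_2U$, and set
\[
b=L^{9K},\qquad Q=L^6,\qquad \xi=\frac1L,\qquad \eps=\frac1{4L^2},\qquad T=\lceil\eta\log_bq\rceil .
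\]
The recursion in this section has nonconstant depth, so we track its errors explicitly.

\subsection{Boxes, flows and a robust mean}

Order the points of $\{0,\dots,q\}\times\{0,\dots,U\}$ coordinatewise. For $P=(\tau,a)\le P'=(\tau',e)$, the \emph{box} $R=[P,P']$ is the set of points between these two corners, and $|R|$ is their number. The columns of $R$ are those in $(\tau,\tau']$. A term $(i,a',e')$ lies in $R$ if $i$ is a column of $R$ and $a\le a'\le e'\le e$.

An \emph{$h$-box} is a box with at least $b^h$ columns. Its \emph{label} is $(k,\lfloor\tau/2^k\rfloor)$, where $k=\lfloor\log_2(\tau'-\tau)\rfloor$. Two boxes with the same label share a column. The boxes that contain a given column have at most $3(L+1)\le4L$ different labels.

For $h\ge1$, a \emph{route} in an $h$-box $R$ is a sequence of $b$ many $(h-1)$-boxes inside $R$, in which the upper corner of each box is at most the lower corner of the next. The boxes of a route have distinct labels. A \emph{flow} is the vector $z(B)=\Pr[B\in\pi]$ of a random route $\pi$, so $\sum_Bz(B)=b$. We ignore boxes that lie on no route. For positive weights $G$ on the $(h-1)$-boxes, define
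\[
\Psi_R(G)=\max_{\text{flows }z}\ \frac1b\sum_Bz(B)\ln\frac{G(B)}{z(B)} .
\]

\begin{lemma}[Choosing a flow]\label{lem:flow}
There is an explicit flow $z=\textsc{Flow}_R(G)$ such that every flow $z'$ satisfies
\[
\frac1b\sum_Bz'(B)\ln\frac{G(B)}{z(B)}\ \le\ \Psi_R(G)+\xi .
\]
\end{lemma}
\begin{proof}
Let $p_1$ be uniform on the routes. Given $p_k$, with flow $z_k$, put
\[
s_k(\pi)=\frac1b\sum_{B\in\pi}\ln\frac{G(B)}{z_k(B)},\qquad p_{k+1}(\pi)=p_k(\pi)\,e^{s_k(\pi)-\kappa_k},
\]
where $\kappa_k$ normalizes $p_{k+1}$. Then
\begin{align*}
\kappa_k&=\E_{p_{k+1}}[s_k]-\KL(p_{k+1}\|p_k)\\
&=\frac1b\sum_Bz_{k+1}(B)\ln\frac{G(B)}{z_{k+1}(B)}+\KL\Bigl(\frac{z_{k+1}}b\Big\|\frac{z_k}b\Bigr)-\KL(p_{k+1}\|p_k)\ \le\ \Psi_R(G).
\end{align*}
The last step is the data processing inequality, since $z_k/b$ is the law of a uniformly random box of a route drawn from $p_k$.

There are at most $(U+1)^{4b}$ routes. Let $J=\lceil4b\ln(U+1)/\xi\rceil$. From $p_{J+1}(\pi)\le1$ we get $\frac1J\sum_{k\le J}s_k(\pi)\le\Psi_R(G)+\xi$ for every route $\pi$. Take $z=\frac1J\sum_{k\le J}z_k$. Concavity of the logarithm gives the claim for the flow of a single route, and averaging gives it for all flows.
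\end{proof}

An ordinary mean can be dominated by rare entries that a sample misses, so we use a substitute. For a nonnegative vector $x$ indexed by labels and a positive integer $m$, let
\[
\phi_m(x)=\max\Bigl\{\exp\Bigl(\frac1m\sum_\lambda\zeta_\lambda\ln\frac{x_\lambda}{\zeta_\lambda}\Bigr)\ :\ 0\le\zeta_\lambda\le1,\ \sum_\lambda\zeta_\lambda=m\Bigr\}.
\]
Terms with $\zeta_\lambda=0$ count as zero, and $\phi_m(x)=0$ if $x$ has fewer than $m$ nonzero entries. By Jensen's inequality, $\phi_m(x)\le\frac1m\sum_\lambda x_\lambda$.

For $\zeta\in[0,1]$ and $u\ge 0$ we have $\zeta\ln(u/\zeta)+\zeta\le\min(1,u)+\ln^+u$, with equality at $\zeta=\min(1,u)$. Here $\ln^+=\max(0,\ln)$. Hence, for every $s>0$,
\begin{equation}\label{eq:dual}
\ln\bigl(s\,\phi_m(x)\bigr)\ \le\ \frac1m\sum_\lambda\bigl(\min(1,sx_\lambda)+\ln^+(sx_\lambda)\bigr)-1,
\end{equation}
with equality when $\sum_\lambda\min(1,sx_\lambda)=m$.

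\begin{lemma}[Sampling the robust mean]\label{lem:mean}
Suppose that $\zeta/q\le x\le\zeta$ for some vector $\zeta$ with entries in $[0,1]$ and sum $b$. Then $\phi_b(x)\in[1/q,1]$. If $\Omega$ contains each label independently with probability $(1+\eps)Q/b$, then w.h.p.
\[
\bigl|\ln\phi_Q(x|_\Omega)-\ln\phi_b(x)\bigr|\le\xi .
\]
\end{lemma}
\begin{proof}
The first claim follows by using $\zeta$ in the definition and from Jensen's inequality.

By continuity there is $s\in[1,q]$ for which the numbers $\omega_\lambda=\min(1,sx_\lambda)$ sum to $b$. Put $g_\lambda=\ln^+(sx_\lambda)\in[0,L]$ and $\bar g=\frac1b\sum_\lambda g_\lambda$. By \eqref{eq:dual}, $\bar g=\ln(s\phi_b(x))\le L$.

Let $A=\sum_{\lambda\in\Omega}\omega_\lambda$ and $Y=\sum_{\lambda\in\Omega}g_\lambda$. Both $A$ and $Y/L$ are sums of independent variables in $[0,1]$, with mean at most $2Q$. Since $\eps^2Q=L^2/16$, the Chernoff bound gives w.h.p.
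\[
Q\le A\le(1+2\eps)Q,\qquad |Y/Q-(1+\eps)\bar g|\le\eps L .
\]
By \eqref{eq:dual}, $\ln(s\phi_Q(x|_\Omega))\le(A+Y)/Q-1\le\bar g+4\eps L$. The feasible vector $(Q/A)\,\omega|_\Omega$ shows that $\ln(s\phi_Q(x|_\Omega))\ge Y/A\ge\bar g-3\eps L$. Finally, $4\eps L=\xi$.
\end{proof}

\subsection{Algorithm Description}

The seed consists of independent sets of labels $\Omega_1,\dots,\Omega_L$, each drawn as in Lemma~\ref{lem:mean}. For every $h$-box $R$ and every \emph{round} $t\in[T]$ we define a number $v_h^t(R)\in[1/q,1]$. It estimates the average weight of a chain with $b^h$ terms in $R$.

At height $0$, $v^t_0(R)$ is the larger of $1/q$ and the largest weight of a term in $R$. At height $h\ge1$:
\begin{enumerate}
\item Let $G^{t-1}(B)=\prod_{t'<t}v^{t'}_{h-1}(B)$ and $z^t=\textsc{Flow}_R(G^{t-1})$.
\item For each label $\lambda$, let $x^t_\lambda$ be the sum of $z^t(B)\,v^t_{h-1}(B)$ over the boxes $B$ with label $\lambda$.
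\item Let $v^t_h(R)$ be $e^{-\xi}\phi_Q(x^t|_{\Omega_h})$, clipped to $[1/q,1]$.
\end{enumerate}
Call $d$ \emph{admissible} if $\beta\ell\le b^d\le\ell$. Note that this forces $1\le d\le L$. With $R^*=[(0,a),(q,e)]$, the output is
\[
\widehat W(a,e)=\max_{d\text{ admissible}}\ \max_{t\le T}\ b^d\bigl(v^t_d(R^*)-1/q\bigr).
\]

\subsection{Analysis}

The vector $x^t$ at height $h$ depends only on the instance and on $\Omega_1,\dots,\Omega_{h-1}$. It satisfies the hypothesis of Lemma~\ref{lem:mean}, with $\zeta_\lambda$ equal to the total of $z^t$ on the label $\lambda$. By a union bound, w.h.p.\ all $h\ge1$, $t$ and $R$ satisfy
\begin{equation}\label{eq:good}
e^{-2\xi}\phi_b(x^t)\ \le\ v^t_h(R)\ \le\ \phi_b(x^t).
\end{equation}
We assume \eqref{eq:good} for the upper and lower bounds.

\subsubsection{Upper Bound}

We have $v^t_h(R)\le\frac1b\sum_Bz^t(B)v^t_{h-1}(B)$. So on some route, the average of $v^t_{h-1}$ is at least $v_h^t(R)$. By induction, $R$ contains a chain with at most $b^h$ terms and weight at least $b^h(v_h^t(R)-1/q)$. Hence $\widehat W\le W$.

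\subsubsection{Lower Bound}

Define the \emph{score} $\sigma_h(R)=\sum_{t\le T}\ln v^t_h(R)$. The next lemma shows that the entropy of a flow is paid only once over all the rounds.

\begin{lemma}[Regret]\label{lem:regret}
For $h\ge1$, every $h$-box $R$ and every flow $z$ in $R$,
\[
\sigma_h(R)\ \ge\ \frac1b\sum_Bz(B)\Bigl(\sigma_{h-1}(B)+\ln\frac1{z(B)}\Bigr)-2\ln|R|-3\xi T .
\]
\end{lemma}
\begin{proof}
For any flow $z'$, omitting the argument $B$,
\[
\frac1b\sum z'\ln\frac{G^t}{z'}=\frac1b\sum z'\ln\frac{G^{t-1}}{z^t}+\frac1b\sum z'\ln\frac{z^tv^t_{h-1}}{z'} .
\]
The first term on the right is at most $\Psi_R(G^{t-1})+\xi$, by Lemma~\ref{lem:flow}. In the second, apply the log-sum inequality within each label. The totals of $z'$ on the labels lie in $[0,1]$ and sum to $b$, so this term is at most $\ln\phi_b(x^t)$. By \eqref{eq:good},
\[
\Psi_R(G^t)\le\Psi_R(G^{t-1})+\ln v^t_h(R)+3\xi .
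\]
Sum over $t$. We have $\Psi_R(G^0)\le2\ln|R|$, since $G^0=1$ and $R$ contains at most $|R|^2$ boxes. Finally, bound $\Psi_R(G^T)$ from below using the flow $z$, and note that $\ln G^T=\sigma_{h-1}$.
\end{proof}

\begin{lemma}[Telescoping]\label{lem:tele}
Let $d$ be admissible. If $R^*$ contains a chain of $k=4b^d$ terms, each of weight at least $\theta$, then $\max_tv^t_d(R^*)\ge e^{-3}b^{-40HK}\theta$.
\end{lemma}
\begin{proof}
Put $P_0=(0,a)$ and $P_u=(i_u,e_u)$, so that the $u$-th term lies in $[P_{u-1},P_u]$. An interval $I=[u,u']$ of indices has the box $[I]=[P_u,P_{u'}]$.

\emph{Segments.} A $0$-segment is an interval of length $1$, and its two \emph{buffers} are its endpoints. For $h\ge1$, an $h$-segment consists of a buffer of length $b^{h-1}$, then $b$ consecutive $(h-1)$-segments (its children), and then another buffer of length $b^{h-1}$. Its length is $b^h(1+2h/b)\le2b^h$. We write $I^-$ and $I^+$ for the buffers of $I$. Place a $d$-segment in $[0,k]$ at a uniformly random offset in $\{0,\dots,k/2-1\}$.

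A box \emph{fits} an $h$-segment $I$ if its lower corner is in $[I^-]$ and its upper corner is in $[I^+]$. There are $n(I)=|[I^-]|\cdot|[I^+]|$ such boxes, and each is an $h$-box inside $[I]$. Define
\[
\rho(I)=\ln n(I)+\min_{R\text{ fits }I}\sigma_h(R),\qquad c(I)=\ln\frac{|[I]|}{|[I^-]|}+\ln\frac{|[I]|}{|[I^+]|}.
\]

\emph{Recursion.} Let $R$ fit $I$. For each child $I'$ of $I$, choose a uniformly random box that fits $I'$. These boxes form a route in $R$, and its flow is $1/n(I')$ on each box that fits $I'$. Lemma~\ref{lem:regret} gives
\[
\rho(I)\ \ge\ \frac1b\sum_{I'}\rho(I')-c(I)-3\xi T .
\]
Every $0$-segment has $\rho(I)\ge T\ln\theta$. At the top we apply Lemma~\ref{lem:regret} to $R^*$ in the same way. Let $\bar c_h$ be the average of $c(I)$ over the $h$-segments, and put $E=\ln(U+1)$. Every box has $\ln|R|\le2E$, so
\begin{equation}\label{eq:score}
\sigma_d(R^*)\ \ge\ T\ln\theta-4E-\sum_{h=1}^{d-1}\bar c_h-3\xi Td .
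\end{equation}

\emph{Summing the costs.} Let $A(u,h)=\ln|[P_u,P_{\min(k,u+b^h)}]|$. This is nondecreasing in $h$ and lies in $[0,2E]$. If an $h$-segment $I$ begins at $u$, then the first term of $c(I)$ is at most $A(u,h+1)-A(u,h-1)$. A given segment begins at any particular $u$ with probability at most $2/k$. So the expected contribution of the first terms to $\sum_h\bar c_h$ is at most
\[
\frac2k\sum_{u=0}^{k-1}\sum_{h=1}^{d-1}\bigl(A(u,h+1)-A(u,h-1)\bigr)\ \le\ 8E .
\]
The second terms are symmetric. Hence some offset has $\sum_h\bar c_h\le16E$. Since $\xi d\le1$, \eqref{eq:score} gives $\sigma_d(R^*)/T\ge\ln\theta-3-20E/T$. Finally, $E\le2H\ln q\le2HKT\ln b$.
\end{proof}

Now take an optimal chain for $W(a,e)$. Its terms of weight below $1/q$ contribute at most $1$. Group the others dyadically by weight. For some $\theta\le1$ there are $k'\le\ell$ terms of weight at least $\theta$ with $W\lesssim1+k'\theta$. Recall that $b\lesssim1$ and $\beta\ell\ge1$.

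If $k'<4b\beta\ell$, then $W\lesssim\beta\ell$. Otherwise, the integer $d$ with $k'/(4b)<b^d\le k'/4$ is admissible, and Lemma~\ref{lem:tele} gives $k'\theta\lesssim b^d\max_tv^t_d(R^*)\le\widehat W+1$. In both cases $W\lesssim\widehat W+\beta\ell$.

\subsubsection{Sample and Space Complexity}

Say that a column is \emph{missed at height $h$} if no box containing it has its label in $\Omega_h$. The number $v^t_h(R)$ depends only on the values $v^{t'}_{h-1}(B)$ with $B\subseteq R$ for which either $t'<t$, or $t'=t$ and the label of $B$ is in $\Omega_h$. By induction, it depends only on columns of $R$ that are missed at fewer than $t$ of the heights $1,\dots,h$.

Let $\Sigma$ consist of the columns that, for some admissible $d$, are missed at fewer than $T$ of the heights $1,\dots,d$. At each height independently, a column avoids being missed with probability at most $8LQ/b$. Since $16LQ\le b^\eta$, $b^T\le bq^\eta$ and $\beta\ell\le b^d\le q$,
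\[
\Pr[i\in\Sigma]\ \le\ \sum_{d}2^d(8LQ)^d\,b^{T-d}\ \le\ L\cdot q^\eta\cdot\frac{bq^\eta}{\beta\ell}\ \le\ \frac{q^{4\eta}}\ell .
\]

To evaluate $\widehat W$, we work with logarithms and recompute every intermediate quantity whenever it is needed. A box or a route is described by $\polylog N$ bits. Each quantity is obtained from earlier ones by a linear combination, a maximum or minimum, a logarithm of a sum of exponentials, or an evaluation of $\ln\phi_Q$. The last is a minimization over the single parameter $\ln s$ in \eqref{eq:dual}, which we do by grid search. An entry of $x^t$ is zero exactly when no route uses its label, so zeros are recognized exactly.

Each operation is $\polylog N$-Lipschitz in the maximum norm. For $\ln\phi_Q$ this holds because $\phi_Q$ is monotone and homogeneous. The computation has depth $O(LJ)=\polylog N$. Hence numbers with $\polylog N$ bits give $\widehat W$ to within an additive $1$, and depth-first evaluation uses $\polylog N$ space. Subtracting $1$ and truncating at $0$ preserves both inequalities of Theorem~\ref{thm:sample}. \qed

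\section{Algorithm for the Block Step: Proof of Theorem~\ref{thm:block}}\label{sec:block}

In this section, \emph{columns} are the level-$h$ nodes. For the analysis, fix in advance one run of the level-$h$ estimator for each column $Z$ and each start $a$. W.h.p.\ all of their outputs $V(Z,a,\cdot)$ are estimates. We condition on these outputs, which are independent of the seed drawn below. The hypothesis $\ell_{h+1}\ge1/\beta$ gives
\begin{equation}\label{eq:small}
\mu_h\le\beta\mu_j\qquad\text{for all }j>h .
\end{equation}

\subsection{Restricting the cuts to a grid}

For $0\le s\le S$, let $\cG_s$ be the set of positions divisible by $U/r^s$. For $a\le e$ in $\cG_s$, put $M_s(Z,a,e)=M(Z,a,e)$ at the columns. At higher levels, define $M_s$ by \eqref{eq:rec} with the cuts restricted to $\cG_s$. Then $M_{s-1}\le M_s$ on $\cG_{s-1}$, and $M_S=M$.

\begin{fact}\label{fact:trim}
Shortening $[a,e)$ at either end by one step of $\cG_s$ decreases $M_s(Z,a,e)$ by at most $\mu_h$. In particular, $M_0\le\mu_h$.
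\end{fact}
\begin{proof}
A solution assigns disjoint intervals with endpoints in $\cG_s$ to its columns. At most one of these intervals contains the removed step, and its column contributes at most $\mu_h$. For the last claim, $\cG_0=\{0,U\}$ has only one step.
\end{proof}

\subsection{Algorithm Description}

For each level $j\in(h,h']$ and each stage $s\in[S]$, draw an independent seed for Theorem~\ref{thm:sample} with $\ell=\ell_j$. Let $\Sigma_{j,s}\subseteq[q]$ be its set.

We define a procedure \textsc{Refine}$(s,X,a)$, for $a\in\cG_s$, that outputs an estimate of $M_s(X,a,\cdot)$ on $\cG_s$. The level-$h'$ estimator is \textsc{Refine}$(S,X,a)$. We first define the auxiliary objects at all nodes. Section~\ref{sec:lazy} shows that few of them have to be computed.

If $X$ is a column, the output is $V(X,a,\cdot)$. Otherwise, if $s=0$, the output is zero, which is an estimate by Fact~\ref{fact:trim} and \eqref{eq:small}. In the remaining case, let $\lfloor c\rfloor$ and $\lceil c\rceil$ denote rounding down and up to the \emph{coarse} grid $\cG_{s-1}$, and proceed as follows.

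\paragraph{Anchors.} Put $A(X)=\{\lfloor a\rfloor\}$. For each node $Z$ above the columns in the subtree of $X$, and each $t\in A(Z)$, run \textsc{Scan}$(Z,t)$ with $\cG=\cG_{s-1}$ and $M'=M_{s-1}$. The scan obtains its estimates from \textsc{Refine}$(s-1,Z_i,\cdot)$. Let $A(Z_i)$ be the set of all anchors of $Z_i$ in these scans. Let $F$ be the output of \textsc{Scan}$(X,\lfloor a\rfloor)$.

\paragraph{Selection.} A start $c\in\cG_s$ is \emph{selected} for a column $Z$ if $\lceil c\rceil\in A(Z)$. For arbitrary positions $c\le c'$, let
\[
\widetilde M(Z,c,c')=\max\{V(Z,a',e'):\ c\le a'\le e'\le c',\ a'\text{ is selected},\ e'\in\cG_s\},
\]
where the maximum of the empty set is $0$. Extend $\widetilde M$ to higher levels by \eqref{eq:rec}. Rounding all cuts down to $\cG_s$ shows that $\widetilde M\le M_s$ on $\cG_s$.

\paragraph{Sampling.} Put $\widehat M=\widetilde M$ at the columns. At a node $Z$ of level $j>h$, apply Theorem~\ref{thm:sample}, with the seed for $(j,s)$, to the weights $w_i=\min(1,\widehat M(Z_i,\cdot,\cdot)/\mu_{j-1})$. Put $\widehat M(Z,\cdot,\cdot)=\mu_{j-1}\widehat W$.

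\paragraph{Output.} Return the rounding of the function
\begin{equation}\label{eq:out}
e\ \mapsto\ \max\bigl\{\widehat M(X,a,e),\ F(\lfloor e\rfloor)-\mu_h\bigr\}.
\end{equation}

\subsection{Main analysis}

We show by induction on $s$ that w.h.p.\ \textsc{Refine}$(s,X,a)$ outputs an estimate for all $X$ and $a$. Assume this for stage $s-1$, and fix $X$ and $a$. The key lemma says that whatever the selected starts miss is made up for on the coarse grid.

\begin{lemma}[Selected or coarse]\label{lem:dich}
Let $Z$ be a node of level $j>h$ in the subtree of $X$, let $t\in A(Z)$, and let $c\le c'$ be points of $\cG_s$ with $t\le c$. Then
\[
M_s(Z,c,c')\ \lesssim\ \widetilde M(Z,c,c')+M_{s-1}(Z,t,\lfloor c'\rfloor)+\beta\mu_j .
\]
\end{lemma}
\begin{proof}
We use induction on $j$. Take children $Z_{i_1},\dots,Z_{i_k}$ and cuts $c_0\le\dots\le c_k$ that attain $M_s(Z,c,c')$.

\emph{The case $j=h+1$.} Apply Lemma~\ref{lem:scan} to \textsc{Scan}$(Z,t)$ with the cuts $\lceil c_u\rceil$. It gives anchors $t_u\le\lceil c_{u-1}\rceil$ in $A(Z_{i_u})$ such that
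\begin{equation}\label{eq:flux}
\sum_uM(Z_{i_u},t_u,\lceil c_u\rceil)\ \lesssim\ M_{s-1}(Z,t,\lceil c'\rceil)+\beta\mu_j\ \le\ M_{s-1}(Z,t,\lfloor c'\rfloor)+2\beta\mu_j .
\end{equation}
The last step uses Fact~\ref{fact:trim} and \eqref{eq:small}.

If $t_u=\lceil c_{u-1}\rceil$, then $c_{u-1}$ is selected for $Z_{i_u}$, and so
\[
M(Z_{i_u},c_{u-1},c_u)\ \lesssim\ \widetilde M(Z_{i_u},c_{u-1},c_u)+\beta\mu_h .
\]
These children contribute $\lesssim\widetilde M(Z,c,c')+\beta\mu_j$ in total.

Otherwise $t_u$ is a coarse point below $\lceil c_{u-1}\rceil$, so $t_u\le c_{u-1}$. Then $M(Z_{i_u},c_{u-1},c_u)\le M(Z_{i_u},t_u,\lceil c_u\rceil)$, and \eqref{eq:flux} bounds the contribution of these children.

\emph{The case $j>h+1$.} Apply Lemma~\ref{lem:scan} with the cuts $\lfloor c_u\rfloor$. These are at least $t$, because $t$ is a coarse point. We get anchors $t_u\le c_{u-1}$ in $A(Z_{i_u})$ such that
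\[
\sum_uM_{s-1}(Z_{i_u},t_u,\lfloor c_u\rfloor)\ \lesssim\ M_{s-1}(Z,t,\lfloor c'\rfloor)+\beta\mu_j .
\]
Apply the induction hypothesis to each $(Z_{i_u},t_u,c_{u-1},c_u)$ and sum over $u$.
\end{proof}

The weights to which Theorem~\ref{thm:sample} is applied at level $j$ depend only on the seeds of earlier stages and the stage-$s$ seeds of lower levels. So they are independent of the seed for $(j,s)$. A sum in \eqref{eq:rec} has at most $\ell_j$ terms, so the additive errors $\beta\mu_{j-1}$ of the children add up to at most $\beta\mu_j$. By induction on the level, w.h.p.
\[
\widehat M\ \le\ \widetilde M\ \lesssim\ \widehat M+\beta\mu_j
\]
at every node of every level $j\ge h$ in the subtree of $X$.

\paragraph{Upper bound.} We have $\widehat M(X,a,e)\le\widetilde M(X,a,e)\le M_s(X,a,e)$. For the other term of \eqref{eq:out}, Lemma~\ref{lem:scan} gives $F(\lfloor e\rfloor)\le M_{s-1}(X,\lfloor a\rfloor,\lfloor e\rfloor)$. This is zero if $\lfloor e\rfloor=\lfloor a\rfloor$. Otherwise, by Fact~\ref{fact:trim}, it is at most $M_{s-1}(X,\lceil a\rceil,\lfloor e\rfloor)+\mu_h\le M_s(X,a,e)+\mu_h$.

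\paragraph{Lower bound.} Let $X$ have level $j$. Lemma~\ref{lem:dich} with $Z=X$ and $t=\lfloor a\rfloor$, followed by the last claim of Lemma~\ref{lem:scan}, gives
\[
M_s(X,a,e)\ \lesssim\ \widehat M(X,a,e)+F(\lfloor e\rfloor)+\beta\mu_j .
\]
By \eqref{eq:small}, the subtraction of $\mu_h$ in \eqref{eq:out} is absorbed by the additive error. A union bound over $X$ and $a$ completes the induction on $s$.

\subsection{One-pass implementation}\label{sec:lazy}

Consider a call \textsc{Refine}$(s,X,a)$ with $s\ge1$ and $X$ above the columns. Say that it \emph{visits} $X$, and that it visits the child $Z_i$ of a visited node $Z$ of level $j>h$ if $i\in\Sigma_{j,s}$. The function $\widehat M(X,\cdot,\cdot)$ depends only on the visited columns. So the call runs its scans only at visited nodes, and runs the level-$h$ estimator from the selected starts only on visited columns. The set $A(Z_i)$ depends only on the part of the stream before $Z_i$, so every start is known in time. The outputs of the level-$h$ estimator are stored. When $X$ ends, we evaluate $\widehat M(X,a,\cdot)$ from them, recomputing the lower values of $\widehat M$ as needed. This takes $\polylog N$ workspace.

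\paragraph{Active columns.} Identify a column with its sequence of child indices $(i_j)_{h<j\le h'}$. Call it \emph{active} if $i_j\notin\bigcup_s\Sigma_{j,s}$ for at most $S$ levels $j$. The computation passes from a node to an unvisited child only through a scan, and this lowers the stage by one. Hence the level-$h$ estimator is run only on active columns. The seeds of different levels are independent and $\ell_j\le q$, so a given column is active with probability at most
\[
\sum_{\substack{I\subseteq(h,h']\\ |I|\le S}}\ \prod_{j\in(h,h']\setminus I}\frac{Sq^{4\eta}}{\ell_j}\ \le\ (2S)^D\,\frac{q^{4\eta D+S}}{\Lambda}\ \lesssim\ \frac{q^{5K^2}}\Lambda .
\]

\paragraph{Number of copies and space.} Give a node one token for each call of \textsc{Refine} on it, and one for each anchor that it inherits in a call on a proper ancestor. The top node has one token. A token at a level-$j$ node causes at most one scan, which creates $\lesssim\ell_j$ tokens at each child. So every node has $\lesssim\Lambda$ tokens.

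A token at a column asks for at most $r$ starts. Hence a column needs $\lesssim r\Lambda$ copies of the level-$h$ estimator, where requests for the same start share one copy. There are $O(q^D)$ nodes and $\Lambda\le q^D$. So the seeds, the tops and all the stored outputs take $\lesssim rq^{2D}$ bits. This proves Theorem~\ref{thm:block}. \qed

\appendix
\section{Deterministic Algorithms}\label{app:det}

For comparison with Theorem~\ref{thm:main}, we record what the fooling-set argument of \cite{GG07,EJ08} gives for large approximation factors.

\begin{fact}
For an integer $1\le\alpha\le N/8$, a deterministic one-pass $\alpha$-approximation needs $\Omega(\sqrt N/\alpha^{3/2})$ bits.
\end{fact}
\begin{proof}
Let $B=4\alpha$ and $k=\lfloor\sqrt{(N-1)/B}\rfloor$. Consider the $k\times Bk$ binary matrices in which each row is divided into $k$ groups of $B$ consecutive entries, with exactly one $1$ in each group. There are $B^{k^2}$ of them. Stream a matrix column by column, in decreasing order of rows. For the entry $(i,j)$, emit $(i-1)Bk+j$ if it is $1$, and $0$ otherwise. Along the nonzero elements of an increasing subsequence, the row and the group never decrease, and at least one of them increases at each step. So the LIS is at most $2k$.

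Suppose that the algorithm uses $m$ bits. Classify the matrices by the memory contents after each column, which gives at most $2^{mBk}$ classes. Mixing the columns of matrices from one class does not change the output, which is at most $2k$. So in each row, at most $2\alpha k=Bk/2$ entries are $1$ in some member of the class, since otherwise a mixed stream would have LIS above $2\alpha k$. By the AM--GM inequality, a class has at most $(B/2)^{k^2}$ members. Hence $mBk\ge k^2$, that is, $m\ge k/B$.
\end{proof}

\end{document}
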